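\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{ex}{Example}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\e}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}
\title{Hives of Hermitian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To almost every pair of Hermitian matrices $A,B$ we assign a hive whose boundary records the eigenvalues of $A$, $B$ and $B-A$. The assignment involves no choices, and for fixed generic eigenvalues it takes the natural measure on such pairs to Lebesgue measure on the hive polytope. This answers a question of Knutson and Tao.

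The entries of the hive are periods of the plane curve $\det(wI+xA+yB)=0$. The same construction applies to singular values of matrix products.
\end{abstract}

\section{Introduction}

\emph{Horn's problem} is to describe the eigenvalues of a sum of two Hermitian matrices in terms of those of the summands. Given $b=(\alpha,\beta,\gamma)$, let $M(b)$ be the set of pairs of $n\times n$ Hermitian matrices $A,B$ such that $A$, $B$, $B-A$ have eigenvalues $\alpha,\beta,\gamma$. By work of Klyachko \cite{Kly} and Knutson and Tao \cite{KT}, $M(b)$ is nonempty exactly when there is a \emph{hive} with boundary $b$, that is, a concave function on a triangular grid with boundary values given by $b$.

More is true. The hives with boundary $b$ form a polytope $H(b)$, and up to an elementary factor the volume of $M(b)$ equals the volume of $H(b)$. Knutson and Tao \cite{KT2} asked for a canonical measure-preserving map from matrices to hives (or, equivalently, to honeycombs) that would account for this equality.

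We construct such a map, see Theorem \ref{main}. The eigenvalues are the points where the curve $\det(wI+xA+yB)=0$ meets three concurrent lines. We open these lines into a triangle, with a parameter $\e$, and deform the curve so that half of its periods stay fixed. In coordinates adapted to the triangle the coefficients of the curve then grow exponentially in $\e$, and their growth rates are the hive. Each entry is a period of the original curve:
$$h_m=\beta_1+\dots+\beta_n+\frac1{2\pi}\im\oint_{\delta_m}\frac{w}{x+y}\,d\log\frac xy .$$
The map is defined and real-analytic on an open set of full measure, and modulo conjugation its fibers are tori. We do not prove that it extends continuously to the remaining null set. The proof uses no representation theory and does not assume the equality of volumes.

The closest earlier work is that of Speyer \cite{Speyer}. He showed that for positive definite $X,Y,Z$ the logarithms of the coefficients of $\det(xX+yY+zZ)$ form a hive up to a bounded error, and he considered the Ronkin function of this polynomial. We use his theorem. Alekseev, Podkopaeva and Szenes \cite{APS} compared the eigenvalue distributions of the Hermitian and tropical problems by a scaling limit. Toric degenerations \cite{HK} give measure-preserving maps onto polytopes of this kind, but for rational data and after auxiliary choices. A link between periods and rhombus inequalities was proposed, for Gelfand--Tsetlin patterns, in \cite{ANXZ}. We know of no earlier measure-preserving map to hives that is free of choices, and of no earlier identification of the hive with periods.

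Our starting point is the paper of Kenyon and Ovenhouse \cite{KO}. They trade a pair of matrices $X,Y$, with the eigenvalues of $X$, $Y$ and $YX^{-1}$ prescribed, for abelian data: a $\C^*$-connection on a honeycomb graph, whose zig-zag monodromies are the eigenvalues. This makes the space of pairs a leaf of a dimer integrable system \cite{GK}, with spectral curve $\det(xX+yY+zI)=0$. Positive definite pairs form a compact real locus in that leaf, and our idea is that the hive should be the vector of action variables on this locus. We use the abelianization in its spectral form, as a line bundle on the curve. For Harnack curves, periods were used as coordinates by Kenyon and Okounkov \cite{KOk}. Deformations which preserve periods are familiar from soliton theory \cite{GS}.

\subsection{Organization}
Section \ref{curvescn} introduces hives and the family of curves. In Sections \ref{bundlescn} and \ref{periodscn} we express the measure on matrices in terms of periods and define the deformation. Section \ref{largescn} treats large $\e$, where the periods are the entries of a hive. In Section \ref{degscn} we show that almost every curve can be deformed into that region. The main theorems are in Section \ref{mapscn}.

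\section{Hives and curves}\label{curvescn}

Throughout, $n\ge3$ and $g=(n-1)(n-2)/2$. The letter $c$ denotes positive constants which, unless stated otherwise, depend only on $n$.

\subsection{Hives}
Let $T=\{m=(i,j,k)\in\Z_{\ge0}^3: i+j+k=n\}$. This triangular grid has $g$ interior points. Two adjacent unit triangles form a \emph{rhombus}. The \emph{slack} of a function $h:T\to\R$ on a rhombus is the sum of its values at the two obtuse vertices minus the sum at the two acute vertices. A \emph{hive} is a function with $h_{00n}=0$ and all slacks nonnegative. Its piecewise linear interpolation is concave.

Let $\alpha,\beta,\gamma\in\R^n$ be decreasing, with $|\alpha|+|\gamma|=|\beta|$, where $|\alpha|=\sum\alpha_i$. We say that $h$ has \emph{boundary} $b=(\alpha,\beta,\gamma)$ if
$$h_{i,0,n-i}=\sum_{l\le i}\alpha_l,\qquad h_{0,j,n-j}=\sum_{l\le j}\beta_l,\qquad h_{n-j,j,0}=|\alpha|+\sum_{l\le j}\gamma_l.$$
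The interior entries of the hives with boundary $b$ form a polytope $H(b)\subset\R^g$. Every rhombus has an interior vertex, so the hives with a vanishing slack lie in finitely many hyperplanes.

Call $b$ \emph{regular} if each of $\alpha,\beta,\gamma$ has distinct entries, and there is no equality
\begin{equation}\label{partial}
\sum_{i\in J_1}\alpha_i+\sum_{i\in J_2}\gamma_i=\sum_{i\in J_3}\beta_i,\qquad 0<\#J_1=\#J_2=\#J_3<n.
\end{equation}
We fix a regular $b$.

\subsection{A family of curves}
For $\e\ge0$ put $z=\e w-x-y$. In the projective plane with coordinates $(x:y:w)$, the lines $x=0$, $y=0$, $z=0$ are concurrent if $\e=0$ and form a triangle if $\e>0$. Let $E(s)=(e^{\e s}-1)/\e$, with $E(s)=s$ at $\e=0$. On the three lines we mark the $3n$ points
$$(1:0:-E(\alpha_i)),\qquad(0:1:-E(\beta_i)),\qquad(-e^{\e\gamma_i}:1:-E(\gamma_i)).$$
A form $P(x,y,w)$ of degree $n$ is \emph{monic} if $w^n$ has coefficient $1$. Let $\A_\e$ be the space of real monic forms which vanish at the marked points. For $\e>0$ we also write $P$ in the coordinates of the triangle:
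\begin{equation}\label{F}
F(x,y,z)=\e^nP\Big(x,y,\frac{x+y+z}\e\Big)=\sum_{m\in T}f_m\,x^iy^jz^k.
\end{equation}

We call $P$ \emph{Hermitian} if $P=\det(wI+xA+yB)$ with $A,B$ Hermitian. Such a $P$ lies in $\A_0$ exactly when $(A,B)\in M(b)$. For $\e>0$ we have
$$F=\det(xX+yY+zI),\qquad X=I+\e A,\quad Y=I+\e B,$$
and $P\in\A_\e$ exactly when $X$, $Y$, $YX^{-1}$ have eigenvalues $e^{\e\alpha_i}$, $e^{\e\beta_i}$, $e^{\e\gamma_i}$.

\begin{lemma}\label{affine}
The spaces $\A_\e$ form a real-analytic bundle $\A$ over $[0,\infty)$ of affine spaces of dimension $g$. Two elements of $\A_\e$ differ by $xyzQ$ with $\deg Q=n-3$. For $P\in\A_\e$ the curve $P=0$ is irreducible, and it meets each of the three lines transversally, at the marked points only.
\end{lemma}
\begin{proof}
Suppose a form vanishes at the marked points and has no $w^n$ term. It has $n+1$ zeros on each of the lines $x=0$ and $y=0$, so it is divisible by $xy$. The quotient has $n$ zeros on $z=0$, so it is divisible by $z$. Such forms make up a space of dimension $g$.

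For $\e>0$ the restrictions of $F$ to the three lines must be
$$\prod_i(e^{\e\alpha_i}x+z),\qquad\prod_i(e^{\e\beta_i}y+z),\qquad e^{\e|\alpha|}\prod_i(x+e^{\e\gamma_i}y).$$
These agree at the vertices of the triangle because $|\alpha|+|\gamma|=|\beta|$. So for $\e>0$ the forms through the marked points make up a space of dimension $g+1$. At $\e=0$ the dimension is at least $g+1$ by semicontinuity, and at most $g+1$ by the first paragraph. This gives the bundle.

The restriction of $P$ to each line is nonzero, with $n$ simple zeros. A monic factor of $P$ of degree $r$ vanishes at $r$ marked points on each line. Its values at the vertices (if $\e>0$), or its terms containing $w^{r-1}$ (if $\e=0$), then give an equality of the form (\ref{partial}). So $r$ is $0$ or $n$.
\end{proof}

Let $\K\subset\A$ be the set of $(\e,P)$ with $P$ Hermitian. The eigenvalues of $A$ and $B$ are prescribed, so $\K$ is compact over bounded intervals of $\e$. Let $W\subset\K$ be the subset where the curve $C=\{P=0\}$ is smooth, and let $W_\e$ be its slice at $\e$.

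\section{Line bundles}\label{bundlescn}

Let $\Omega=w\,dx\wedge dy+x\,dy\wedge dw+y\,dw\wedge dx$. If $C$ is smooth, the residues $\omega_Q=\operatorname{Res}(Q\Omega/P)$, for the $g$ monomials $Q$ of degree $n-3$, are a basis of holomorphic differentials. If $P$ is also real, let $\sigma$ be complex conjugation on $C$, and let
$$\Lambda=\{\delta\in H_1(C,\Z):\sigma\delta=-\delta\}.$$
This lattice has rank $g$. For a basis $\delta_1,\dots,\delta_g$ of $\Lambda$ put
$$\rho(P)=\Big|\det\Big(\oint_{\delta_l}\omega_Q\Big)_{l,Q}\Big|.$$
The entries of this matrix are purely imaginary. A real combination of the $\omega_Q$ whose periods on $\Lambda$ vanish has only real periods, and is therefore zero. Hence $\rho(P)>0$.

We use the following description of pairs of matrices by line bundles.

\begin{thm}[{\cite[\S3]{Beauville}, \cite{Vinnikov}}]\label{classical}
Let $P$ be a monic form with smooth curve $C$.
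\begin{enumerate}
\item[(a)] The group $\mathrm{PGL}_n(\C)$ acts freely on the complex pairs $(A,B)$ with $\det(wI+xA+yB)=P$. Taking the cokernel identifies the quotient with the complement of the theta divisor $\Theta$ in $\Pic^{g-1}(C)$. This holds in families as $P$ varies.
\item[(b)] If $P$ is Hermitian, the Hermitian pairs with determinant $P$, up to unitary conjugation, correspond to one component of the fixed locus of $L\mapsto K_C\otimes(\overline{\sigma^*L})^{-1}$. This is a real torus of dimension $g$, with first homology $\Lambda$.
\end{enumerate}
\end{thm}

By (a), the map $(A,B)\mapsto P$ is a submersion wherever $C$ is smooth. The same is then true of its restriction from Hermitian pairs to real forms. In particular $W$ is open in $\A$.

\begin{lemma}\label{density}
On smooth Hermitian forms, the integral of Lebesgue measure $dA\,dB$ along the fibers of $(A,B)\mapsto P$ is $c\,\rho(P)\,dP$. Here $dP$ is Lebesgue measure on the coefficients.
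\end{lemma}
\begin{proof}
The complex pairs with smooth curve carry two nowhere vanishing algebraic volume forms. One is $dA\,dB$. The other is the product of $dP$, the Haar form on $\mathrm{PGL}_n$, and the translation-invariant form $\xi=\bigwedge_Q\omega_Q$ on $\Pic^{g-1}(C)$. Their ratio is invariant under conjugation. For fixed $P$ it is a unit on $\Pic^{g-1}(C)\setminus\Theta$, and so it is constant, because $\Theta$ is irreducible and ample. It is therefore a unit on the space of smooth monic forms. The discriminant is irreducible, so the ratio is a constant times a power of $\Disc P$.

Now scale $A$ and $B$ by a common factor. The form $dA\,dB$ has weight $2n^2$, and $dP$ has weight $\sum_{d=1}^nd(d+1)=n(n+1)(n+2)/3$. For $Q=x^iy^jw^k$ the weight of $\omega_Q$ is $k+1-n$, so $\xi$ has weight $-n(n-1)(n-2)/3$. The weights of $dP$ and $\xi$ add up to $2n^2$, while $\Disc P$ has weight $2n(n-1)^2\ne0$. So the ratio is constant.

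Restrict to Hermitian pairs, and integrate over $\mathrm{PU}(n)$ and over the torus of Theorem \ref{classical}(b). The integral of $|\xi|$ over this torus is $\rho(P)$.
\end{proof}

The \emph{natural measure} $\nu_b$ on $M(b)$ is defined by $dA\,dB=\nu_b\,db$, where $db$ is Lebesgue measure on the hyperplane $|\alpha|+|\gamma|=|\beta|$. It makes sense for every regular $b$, because $(A,B)\mapsto b$ is a proper submersion there. Indeed, a linear relation among the differentials of the eigenvalues gives a matrix which is at once a polynomial in $A$, in $B$ and in $B-A$. Since $P$ is irreducible, $A$ and $B$ have no common invariant subspace, so this matrix is scalar and the relation is the one given by the trace. It follows also that the total mass of $\nu_b$ is continuous on the set of regular $b$.

\section{Periods}\label{periodscn}

For nonvanishing holomorphic functions $v_1,v_2$ put
$$\eta(v_1,v_2)=\log|v_1|\,d\arg v_2-\log|v_2|\,d\arg v_1.$$
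This form is antisymmetric and additive under products in each argument. We have $d\eta=\im(d\log v_1\wedge d\log v_2)$, so $\eta$ is closed on any complex curve. For $\e>0$ define
$$\theta_\e=\frac1\e\,\eta\Big(\frac xz,\frac yz\Big),\qquad\text{so that}\quad d\theta_\e=\im\frac{\Omega}{xyz}.$$

To include $\e=0$, put $t=x/y$ and $\lambda=w/(x+y)$. Then
$$\e\theta_\e=-\eta(t,1+t)-\eta(t,1-\e\lambda).$$
The form $\eta(t,1+t)$ is exact: up to sign it is the differential of the Bloch--Wigner dilogarithm of $-t$. So on cycles which also avoid the line $x+y=0$ we may replace $\theta_\e$ by
$$\theta'_\e=-\frac1\e\,\eta(t,1-\e\lambda).$$
This is real-analytic in $\e$ at $\e=0$, and $\theta'_0$ differs from $-\im(\lambda\,d\log t)$ by an exact form.

The \emph{period} of a cycle on $C$ which avoids the marked points is its integral against $\theta_\e$, or against $\theta'_0$ if $\e=0$. If the cycle moves continuously with $(\e,P)\in W$, its period is a real-analytic function. Small loops around the marked points have periods $\pm2\pi\alpha_i$, $\pm2\pi\beta_i$, $\pm2\pi\gamma_i$, which do not depend on $(\e,P)$. So a class in $H_1(C,\Z)$ determines its period, locally on $W$, up to an additive constant. This constant lies in the countable group $G_b$ generated by the $3n$ numbers just listed.

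Let $\Pi=(\Pi_1,\dots,\Pi_g)$ be the periods of a basis of $\Lambda$.

\begin{lemma}\label{coords}
In the coordinates on $\A_\e$ given by the coefficients of $Q$, we have $|\det\partial\Pi/\partial Q|=\rho(P)$. In particular $(\e,\Pi)$ are local coordinates on $W$.
\end{lemma}
\begin{proof}
Move $P$ in the direction $\dot P=xyzQ$. By Stokes' theorem the period of $\delta$ changes at the rate
$$\pm\im\oint_\delta\operatorname{Res}\Big(\frac{\dot P}{P}\,\frac{\Omega}{xyz}\Big)=\pm\im\oint_\delta\omega_Q.$$
This holds at $\e=0$ as well, by continuity. For $\delta\in\Lambda$ the integral is purely imaginary.
\end{proof}

Two choices of $\Pi$ differ by a translation and an element of $\mathrm{GL}_g(\Z)$. The local conditions $\Pi=\text{constant}$ therefore define a flow on $W$, with $\e$ as time. We call its maximal solutions \emph{trajectories}. The flow preserves the measure
$$\mu=c_0\,|d\Pi_1\wedge\dots\wedge d\Pi_g|$$
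on the slices $W_\e$. The constant $c_0$ will be fixed in Section \ref{chart}.

At $\e=0$ the restrictions of $P$ to the three lines are monic polynomials whose roots are given by $\alpha,\beta,\gamma$. Hence $dP=c\,V(b)\,db\,dQ$, where
$$V(b)=\prod_{i<j}(\alpha_i-\alpha_j)(\beta_i-\beta_j)(\gamma_i-\gamma_j).$$
Lemmas \ref{density} and \ref{coords} now show that on pairs with smooth curve,
\begin{equation}\label{push}
\text{the image of $\nu_b$ in $W_0$ is $c\,V(b)\,\mu$.}
\end{equation}
For $\e>0$ the same argument shows that $dA\,dB$, conditioned on $b$, maps to a multiple of $\mu$ on $W_\e$.

\section{Large $\e$}\label{largescn}

A \emph{Vinnikov form} is a polynomial $\det(xX+yY+zZ)$ with $X,Y,Z$ positive definite Hermitian. If $z^n$ has coefficient $1$ we may take $Z=I$. The coefficients $f_m$ of a Vinnikov form are positive.

\begin{thm}[\cite{Speyer}]\label{speyer}
There is a constant $R_0=R_0(n)$ with the following properties. If $F$ is a Vinnikov form, all slacks of $\log f$ are at least $-R_0$. Conversely, if $F$ has positive coefficients and all slacks of $\log f$ are at least $R_0$, then $F$ is a Vinnikov form.
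\end{thm}

After increasing $R_0$, the curve in the second case is also smooth. This is the starting point of Viro's patchworking, see \cite[Ch.~11, \S5]{GKZ}.

\subsection{Dominant monomials}
Call $u:T\to\R$ \emph{$R$-separated} if for each $m$ there is a $p\in\R^3$ such that
\begin{equation}\label{sep}
u_m+m\cdot p>u_{m'}+m'\cdot p+R\qquad\text{for all }m'\ne m.
\end{equation}
Such functions form an open convex set. If all slacks of $u$ exceed $R$, then $u$ is $R$-separated. To see this, note that $q(m)=-m\cdot m/2$ has all slacks equal to $1$, so $u$ is the sum of a concave function and $R'q$ for some $R'>R$. For $q$ the choice $p=m$ gives a margin of $1$.

Let $F$ have coefficients $e^{u_m}$, with $u$ being $R$-separated and $R$ large. For $p$ as in (\ref{sep}), let $a_m$ be the mean of $\log|F/x^iy^jz^k|$ over the torus with radii $e^{p_1},e^{p_2},e^{p_3}$. These are the intercepts of the facets of the Ronkin function of $F$. Part (c) below is a version of Deninger's formula for the Mahler measure \cite{Deninger}.

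\begin{lemma}\label{ronkin}
For a suitable $R=R(n)$ the following hold.
\begin{enumerate}
\item[(a)] The map $u\mapsto a$ is a real-analytic diffeomorphism onto its image, with $|a_m-u_m|\le1$. The image contains every $(R+2)$-separated function.
\item[(b)] Let $F$ be a Vinnikov form with $f_{00n}=1$, and let $\e>0$. Then $F$ comes from a point $(\e,P)\in\K$ if and only if $a/\e$ has boundary $b$.
\item[(c)] If the curve is smooth, there are cycles $\delta_m$ on it, with classes in $\Lambda$, such that
$$a_m=\log f_{0n0}-\frac1{2\pi}\oint_{\delta_m}\eta\Big(\frac xz,\frac yz\Big).$$
\end{enumerate}
\end{lemma}
\begin{proof}
(a) On the torus, $F/f_mx^iy^jz^k$ is $1$ plus a sum of terms each smaller than $e^{-R}$. So $a_m-u_m$ is the constant term of the Laurent expansion of its logarithm. It does not depend on $p$, and it is $O(e^{-R})$ together with its first derivatives in $u$. The domain is convex, so the map is injective. If $h$ is $(R+2)$-separated, then $u\mapsto h-(a(u)-u)$ is a contraction of the ball $\max|u_m-h_m|\le1$, and its fixed point solves $a(u)=h$.

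(b) If $m$ is on a side of $T$, only the monomials on that side contribute to the constant term. For example, let $m=(i,0,n-i)$, and write $F(x,0,1)=\prod(1+s_lx)$ with $s_1\ge\dots\ge s_n>0$. By Rouch\'e's theorem $i$ roots lie inside the circle, and Jensen's formula gives $a_m=\log(s_1\cdots s_i)$. The other two sides are similar.

(c) Put $z=1$ and $p_3=0$. Let $\delta_m$ be the part of the curve where $|x|=e^{p_1}$ and $|y|>e^{p_2}$, oriented by increasing $\arg x$. Conjugation reverses this cycle. For each $x$ on the circle, $F(x,\cdot,1)$ has leading coefficient $f_{0n0}$ and has $j$ roots with $|y|<e^{p_2}$. By Jensen's formula,
$$a_m=\log f_{0n0}+\frac1{2\pi}\oint_{\delta_m}\log|y|\,d\arg x-i\,p_1,$$
where $i$ is the first entry of $m$. As $x$ goes once around its circle with $y$ fixed on its own, $F$ winds $i$ times around $0$. Only the outer roots contribute to this winding. Hence $\oint_{\delta_m}\log|x|\,d\arg y=2\pi i\,p_1$, and (c) follows.
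\end{proof}

\subsection{Hives as coordinates}\label{chart}
Let $R_1=\max(R+2,R_0+4)$. Suppose that $h\in H(b)$, $\e>0$, and all slacks of $\e h$ exceed $R_1$. By Lemma \ref{ronkin}(a) there is a unique form $F$ with $R$-separated logarithmic coefficients and $a=\e h$. It satisfies
\begin{equation}\label{close}
|\log f_m-\e h_m|\le1,
\end{equation}
and $f_{00n}=1$ since $a_m=u_m$ at a corner of $T$. By Theorem \ref{speyer} it is a Vinnikov form with smooth curve. By Lemma \ref{ronkin}(b) it gives a point of $W$.

These points form an open set $W_\infty\subset W$, with coordinates $(\e,h)$. It contains every point of $W$ with $\e>0$ at which all slacks of $\log f$ exceed $R_1+4$. By Lemma \ref{ronkin}(c),
\begin{equation}\label{hper}
h_m=|\beta|-\frac1{2\pi}\oint_{\delta_m}\theta_\e .
\end{equation}
So the trajectories in $W_\infty$ are the rays $h=\text{constant}$. There is one for each $h\in H(b)$ with positive slacks.

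The interior $h_m$ are coordinates on the slices, so the $g$ corresponding classes $\delta_m$ generate a sublattice of finite index in $\Lambda$. These classes vary continuously over the convex set of all $u$ with slacks above $R_1-4$, where every curve is smooth. The index therefore depends only on $n$. We choose $c_0$ so that $\mu$ is Lebesgue measure $dh$ on the slices of $W_\infty$.

\section{Degenerations}\label{degscn}

A trajectory might reach a singular curve in finite time, or it might stay outside $W_\infty$ forever. We show that almost no trajectory does either.

\subsection{Finiteness}
By \emph{definable} we mean definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DM}. We use the following standard facts \cite{vdD}. Definable families are topologically trivial over the pieces of a finite partition, by definable homeomorphisms. Their members have a bounded number of components. Definable choices exist. A definable function of one variable is piecewise continuous and monotone.

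By the Cauchy--Crofton formula, these facts imply that the curves in a definable family have length $O(s)$ inside balls of radius $s$. Likewise a definable function with values in the circle has bounded total variation along them.

Apply triviality to the semialgebraic family of smooth real curves $F=0$ which meet $xyz=0$ in $3n$ distinct points, with these points removed. On each connected piece of the resulting partition, a basis of $\Lambda$ is represented by a semialgebraic family of cycles. The integrals of $\eta$ over these cycles are definable. This follows from the theorem of Cluckers and Miller \cite{CM} that sums of products of globally subanalytic functions and their logarithms are closed under integration.

Pulling back by (\ref{F}), we cut $W\cap\{\e>0\}$ into finitely many definable sets $\ZZ$, each with a definable choice of periods $\Pi:\ZZ\to\R^g$. We call these sets \emph{cells}.

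\begin{lemma}\label{flux}
Let $(S_r)_{r>0}$ be a definable family of subsets of a cell, of dimension at most $g$ for small $r$. Suppose there is a null set $\mathcal N\subset\R^g$ such that, along every definable path $s(r)\in S_r$, the periods $\Pi(s(r))$ converge to a point of $\mathcal N$ as $r\to0$. Then for each $\e_0\ge0$, the $\mu$-measure of the set of points of $W_{\e_0}$ whose trajectory meets $S_r$ tends to $0$ with $r$.
\end{lemma}
\begin{proof}
By definable choice, the sets $\Pi(S_r)$ are uniformly bounded for small $r$, and each of their limit points as $r\to0$ is the limit along a definable path. The set of limit points is thus compact and null. So the volume of $\Pi(S_r)$ tends to $0$.

Since $\dim S_r\le g$, almost every fiber of $\Pi$ on $S_r$ is finite. The finite fibers have at most $N$ points, with $N$ independent of $r$.

Take a point of $S_r$ whose trajectory crosses $W_{\e_0}$. Near this point the flow to $W_{\e_0}$ is defined, and in period coordinates it is an affine map of determinant $\pm1$. Cut the set of such points into countably many Borel pieces on which this description holds. The measure in question is at most $c_0$ times the sum of the volumes of their images under $\Pi$. This is at most $c_0N\operatorname{vol}\Pi(S_r)$.
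\end{proof}

\subsection{Singular limits}

\begin{lemma}\label{singular}
Let $(\e(r),P(r))$ be a definable path in a cell which converges, as $r\to0$, to a point $(\e_*,P_*)\in\K$ with singular curve $C_*$. Then $\Pi$ converges along the path. The limit lies on one of the countably many hyperplanes $\sum k_l\Pi_l=\kappa$, with $k\in\Z^g\setminus\{0\}$ and $\kappa\in G_b$.
\end{lemma}
\begin{proof}
The curve $C_*$ is smooth at the marked points. Remove fixed small balls around these points. For small $r$ this removes $3n$ discs from the curve $C_r$ of $P(r)$. On the rest of $C_r$ the form $\theta_\e$ (or $\theta'_\e$, if $\e_*=0$) is uniformly bounded. The cycles defining $\Pi$ can be replaced by a definable family of homologous cycles in this part of $C_r$, and these have bounded length. So $\Pi$ is bounded, and by definability it converges.

Let $N_r$ be the part of $C_r$ inside small balls around the singular points of $C_*$. It is a disjoint union of Milnor fibers, each connected and with nonzero first homology \cite{Milnor}. Since $C_*$ is irreducible, $C_r\setminus N_r$ is connected. So $H_2(C_r)\to H_2(C_r,N_r)$ is onto, and $H_1(N_r)\to H_1(C_r)$ is injective.

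We claim that $H_1(N_r)$ contains a class $\delta\ne0$ with $\sigma\delta=-\delta$. If $C_*$ has a nonreal singular point, take $\delta=\delta_0-\sigma\delta_0$ for a nonzero class $\delta_0$ in its Milnor fiber. Otherwise take a real singular point, with Milnor fiber $N$. This point is not isolated in the real locus of $C_*$, because for real $(x,y)$ all roots $w$ of $P_*$ are real. So the fixed set $N^\sigma$ is a compact $1$-manifold with nonempty boundary, and $\chi(N^\sigma)\ge1$. The Lefschetz formula gives
$$\operatorname{tr}\big(\sigma\,|\,H_1(N)\big)=1-\chi(N^\sigma)\le0.$$
So $-1$ is an eigenvalue of $\sigma$, which proves the claim.

For any smaller radius, the part of $C_r$ in the smaller balls is a deformation retract of $N_r$ once $r$ is small enough. We may therefore let the radius tend to $0$ definably with $r$, and represent $\delta$ by a definable family of cycles in the shrinking balls. Their lengths tend to $0$, and so do their periods. But the period of $\delta$ is $\sum k_l\Pi_l-\kappa$, with $k\neq0$ and $\kappa\in G_b$ independent of $r$.
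\end{proof}

\subsection{Tropical limits}

\begin{lemma}\label{tropical}
Along a definable path in a cell with $\e\to\infty$, the function $\e^{-1}\log f$ converges to a hive $h\in H(b)$. Moreover $\Pi$ converges to $L(h)$, where $L:\R^T\to\R^g$ is a linear map with entries in $\pi\Z$.
\end{lemma}
\begin{proof}
In this proof the constants may depend on the path. The coefficients $f_m$ are monotone in $X$ and $Y$, whose eigenvalues lie between $e^{-c\e}$ and $e^{c\e}$. So $\e^{-1}\log f$ is bounded, and by definability it has a limit $h$. This is a hive by Theorem \ref{speyer}. Its boundary is $b$, because the coefficients on the sides of $T$ are given by elementary symmetric functions of the eigenvalues.

Let $\Gamma\subset\R^2$ be the tropical curve of $h$, that is, the set of $p$ where $\max_m(h_m+ip_1+jp_2)$ is attained at least twice. Since $h$ is a hive, each edge of $\Gamma$ has direction $\mathbf e=(1,0)$, $(0,1)$ or $(1,1)$. The coordinates of the vertices are differences of entries of $h$. Put $z=1$ and
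$$p=(\log|x|,\log|y|),\qquad\phi=(\arg x,\arg y).$$
Then $\e\theta_\e=p\wedge d\phi$, where $\wedge$ is the determinant on $\R^2$. Let $d=1+\max_m|\log f_m-\e h_m|$, which is $o(\e)$, and let $D_0=\sqrt{d\e}$. Thus $d\ll D_0\ll\e$.

At a point of the curve, no monomial exceeds the sum of the others in absolute value. So $p$ is within $O(d)$ of $\e\Gamma$. Suppose $p$ is at distance at least $D_0$ from the vertices of $\e\Gamma$. Then it is close to a unique edge, of direction $\mathbf e$. Let $D$ be the distance from $p$ to the nearer endpoint of that edge. We claim that
\begin{equation}\label{lock}
\mathbf e\wedge\phi\ \text{ is within $O(e^{-cD})$ of an odd multiple of $\pi$.}
\end{equation}

By symmetry assume $\mathbf e=(1,1)$. The largest monomials all have the same exponent $k$ of $z$, and monomials with any other exponent of $z$ are smaller by a factor $O(e^{-cD})$. So the coefficient $G(x,y)$ of $z^k$ in $F$ is $O(e^{-cD})$ times its own largest term. Now $F$ has no zeros with $x,y,z$ in the upper half-plane, and this property survives differentiation and setting $z=0$. Hence $G$ is a multiple of a product of forms $x+sy$ with $s>0$. It follows that $|G|$ is at least $c\,|\arg(-x/y)|^n$ times its largest term. This proves (\ref{lock}).

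Each cycle defining $\Pi$ is a sum of loops in a definable family. Take one loop, and lift $\phi$ continuously along it. The total variation of $\phi$ is bounded. Cut the loop whenever $p$ passes the midpoint of a bounded edge of $\e\Gamma$. This gives a bounded number of arcs. On the $l$th arc, $p$ stays near the half-edges and rays issuing from one vertex $\e v_l$.

On this arc we have $\int(p-\e v_l)\wedge d\phi=O(D_0)$. Within distance $D_0$ of the vertex, this follows from the bound on the variation of $\phi$. Elsewhere $p-\e v_l=s\,\mathbf e+O(d)$ with $|s|=O(D)$, and the term $O(d)$ contributes $O(d)$. Finally $\int D\,|d(\mathbf e\wedge\phi)|=O(1)$ by (\ref{lock}), because the arc splits into a bounded number of pieces on which $D$ and $\mathbf e\wedge\phi$ are both monotone.

Let $\phi_l$ be the value of $\phi$ at the end of the $l$th arc. Summing by parts around the loop,
$$\oint\theta_\e=\sum_lv_l\wedge(\phi_l-\phi_{l-1})+o(1)=\sum_l(v_l-v_{l+1})\wedge\phi_l+2\pi\,v_1\wedge\mathbf k+o(1),$$
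where $\mathbf k\in\Z^2$ is the winding vector of the loop. Each $v_l-v_{l+1}$ is zero or is the direction $\mathbf e$ of the edge just crossed, multiplied by an integer combination of entries of $h$. By (\ref{lock}), the period is therefore $o(1)$ plus $\pi$ times an integer combination of entries of $h$, with bounded coefficients. By definability it converges, and the limit has the stated form.
\end{proof}

\begin{prop}\label{complete}
Let $\e_0\ge0$. For almost every point of $W_{\e_0}$, the trajectory is defined for all $\e\in[0,\infty)$ and enters $W_\infty$.
\end{prop}
\begin{proof}
Fix $\e_1>\e_0$. Since $\K$ is compact over $[0,\e_1]$, a trajectory which cannot be continued over this interval meets
$$S_r=\{(\e,P)\in W:\ 0<\e\le\e_1,\ |\Disc P|=r\}$$
for all small $r$. For all but finitely many $r$ this set has dimension at most $g$. A definable path $s(r)\in S_r$ converges to a point of $\K$ with singular curve. By Lemmas \ref{singular} and \ref{flux}, applied in each cell, such trajectories form a null set. Now let $\e_1$ run through the integers.

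A trajectory which exists for all $\e$ and never enters $W_\infty$ meets, for all $r$, the set $S'_r$ of points of $W_{1/r}$ at which some slack of $\log f$ is at most $R_1+4$. Along a definable path in these sets, the hive $h$ of Lemma \ref{tropical} has a vanishing slack. Such hives lie in finitely many affine spaces of dimension $g-1$. Their images under the countably many maps $L$ form a null set in $\R^g$. So Lemma \ref{flux} applies again.
\end{proof}

\section{The hive map}\label{mapscn}

Let $(A,B)\in M(b)$, and suppose the curve of $P=\det(wI+xA+yB)$ is smooth. Follow the trajectory starting at $(0,P)$, and let $f_m(\e)$ be the coefficients (\ref{F}) along it. Define
\begin{equation}\label{def}
h_m(A,B)=\lim_{\e\to\infty}\frac1\e\log f_m(\e).
\end{equation}
Let $M^\circ(b)$ be the set of pairs for which the trajectory exists for all $\e$, and the limit exists and has positive slacks. By Section \ref{chart}, this happens exactly when the trajectory enters $W_\infty$.

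\begin{thm}\label{main}
Let $b$ be regular. The set $M^\circ(b)$ is open and of full measure in $M(b)$, and $h:M^\circ(b)\to H(b)$ is a real-analytic submersion onto an open subset of full measure. It has the following properties.
\begin{enumerate}
\item[(a)] The image of $\nu_b$ is $c\,V(b)$ times Lebesgue measure on $H(b)$, where $c$ depends only on $n$.
\item[(b)] Two pairs in $M^\circ(b)$ have the same hive if and only if they have the same polynomial $\det(wI+xA+yB)$. Each fiber of $h$, modulo unitary conjugation, is a torus of dimension $g$.
\item[(c)] For each $m$ there is a cycle $\delta_m$ on the curve of $(A,B)$, locally constant in homology as the pair varies, such that
$$h_m(A,B)=|\beta|+\frac1{2\pi}\im\oint_{\delta_m}\frac{w}{x+y}\,d\log\frac xy.$$
\end{enumerate}
\end{thm}
\begin{proof}
The trajectories which enter $W_\infty$ are labelled by the hives with positive slacks. By (\ref{close}) the label is the limit (\ref{def}).

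By Proposition \ref{complete} with $\e_0=0$, almost every trajectory starting in $W_0$ enters $W_\infty$. By the same proposition with $\e_0=1,2,\dots$, the trajectory of almost every $h\in H(b)$ extends back to $W_0$. Both conditions are open. So the flow gives a real-analytic diffeomorphism between open subsets of full measure in $W_0$ and in $H(b)$. It takes $\mu$ to Lebesgue measure.

Compose this with $(A,B)\mapsto P$. Theorem \ref{classical} gives (b). Transporting the cycles of (\ref{hper}) back along the trajectory gives (c). By (\ref{push}), the restriction of $\nu_b$ to the pairs with smooth curve is carried by $M^\circ(b)$, and its image is $cV(b)$ times Lebesgue measure.

It remains to see that the pairs with singular curve are $\nu_b$-null. They form a proper algebraic subset of the space of all Hermitian pairs, so this is true for almost every $b$. For such $b$ the total mass of $\nu_b$ is $cV(b)\operatorname{vol}H(b)$. The total mass is continuous at every regular $b$, and $\operatorname{vol}H(b)$ is upper semicontinuous. So for every regular $b$ the total mass is at most $cV(b)\operatorname{vol}H(b)$, which is the mass of $M^\circ(b)$.
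\end{proof}

\begin{ex}
For $n=3$ a hive has a single interior entry, and $H(b)$ is an interval. The forms in $\A_0$ are the cubics $P_0+s\,xy(x+y)$. By Theorem \ref{main}(c) and the proof of Lemma \ref{coords},
$$\Big|\frac{dh_{111}}{ds}\Big|=\frac1{2\pi}\Big|\oint_{\delta_{111}}\operatorname{Res}\frac{\Omega}{P}\Big|.$$
So the interior entry is an antiderivative of a complete elliptic integral.
\end{ex}

\subsection{Products}
Let $X,Y$ be positive definite, and let $b$ consist of the logarithms of the eigenvalues of $X$, $Y$ and $YX^{-1}$. Prescribing $b$ is the same as prescribing the singular values of $X^{-1/2}$, of $Y^{1/2}$ and of their product. If $b$ is regular and the curve $\det(xX+yY+zI)=0$ is smooth, this form is a point of $W_1$. We define $h(X,Y)$ by (\ref{def}), starting the trajectory at $\e=1$.

\begin{thm}
For every regular $b$, the map $h$ is a real-analytic diffeomorphism from an open subset of full measure in the space $W_1$ of smooth Vinnikov curves with boundary $b$ onto an open subset of full measure in $H(b)$.

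Suppose $(X,Y)$ is random, with a density that depends only on $b$. Then $h(X,Y)$ is almost surely defined, and conditionally on $b$ it is uniformly distributed in $H(b)$.
\end{thm}
\begin{proof}
The first statement is proved as in Theorem \ref{main}, with $W_1$ in place of $W_0$, and again $\mu$ goes to Lebesgue measure. Almost surely $b$ is regular and the curve is smooth. By the remark following (\ref{push}), the conditional law of the curve is a multiple of $\mu$.
\end{proof}

\end{document}
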